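\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\begin{document}

\centerline{\Large\bf The Renormalization Horseshoe for Critical Exponents Near One}

\vskip15pt
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{\bf Abstract}

We prove the renormalization conjecture for unimodal maps whose critical exponent $r$ is close to one. The result covers all combinatorial types whose recurrence depth is at most a constant times $1/(r-1)$. These types have unbounded periods, and every finite set of types is included when $r$ is close enough to one. Each two-sided sequence of such types is carried by a unique orbit of the renormalization operator. This orbit is hyperbolic with one expanding direction, and it attracts exponentially the renormalizations of every symmetric S-unimodal map with the same combinatorics. The proof uses real variables only. It also expresses the growth of the generalized Feigenbaum constants, as $r\to1$, in terms of topological entropy.

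\vskip15pt
\centerline{\bf Contents}

\S1 Introduction.

\S2 The Renormalization Operator and the Tent Maps.

\quad \S2.1 The operator in coordinates.

\quad \S2.2 The doubling type.

\quad \S2.3 A lemma on tent maps.

\quad \S2.4 The other types.

\S3 The Construction of the Horseshoe.

\quad \S3.1 Two cones.

\quad \S3.2 The construction.

\quad \S3.3 The basin of attraction.

\quad \S3.4 The rate of expansion.

\vskip15pt
\centerline{\Large\bf \S1 Introduction}

\vskip5pt
{\bf The renormalization operator.}
Fix a real number $r>1$. We consider the maps of $[-1,1]$ of the form
\[ f(x)=1-a\,h(|x|^r),\qquad 1<a\le2, \]
where $h$ is an increasing diffeomorphism of $[0,1]$. The map $h$ is determined by its nonlinearity $\eta=h''/h'$, which we assume to be Lipschitz. We write $f=(a,\eta)$ and put
\[ {\rm dist}(f,\tilde f)=|a-\tilde a|+\|\eta-\tilde\eta\|, \]
where $\|\cdot\|$ is the supremum norm.

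Let $p\ge2$, $\lambda=f^p(0)\ne0$, $J=[-|\lambda|,|\lambda|]$ and $J_k=f^k(J)$. We call $f$ {\em renormalizable} if, for some $p$, the intervals $J_0,\dots,J_{p-1}$ have disjoint interiors, $J_p\subset J$, and $f^{2p}(0)/\lambda<0$. For the smallest such $p$ we put
\[ Rf(x)=\lambda^{-1}f^p(\lambda x). \]
This map has the same form as $f$. The positions of the intervals $J_k$ define an order on ${\bf Z}/p$, called the {\em type} of $f$. The type is {\em prime}: there is no divisor $1<q<p$ of $p$ for which every residue class modulo $q$ is an interval of this order. Conversely, a period which gives a prime order is the smallest one. The type with $p=2$ is called {\em doubling}. These facts can be found in [CE] and [MS].

\vskip5pt
{\bf Universality.}
Feigenbaum [F] and Coullet and Tresser [CT] explained the universal scaling of period doubling by a hyperbolic fixed point of $R$. Jiang, Morita and Sullivan [JMS] constructed the expanding direction at the quadratic doubling fixed point. They stated the conjecture for all types, and they raised the question of power law critical points. In that generality it reads as follows.

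\vskip5pt
{\bf Conjecture.} {\em For every $r>1$, each periodic sequence of types is carried by a hyperbolic periodic point of $R$ with one expanding direction. More generally, $R$ is hyperbolic on its limit set, with one-dimensional unstable and codimension one stable directions.}

\vskip5pt
For $r=2$ this is a theorem, by the work of Lanford [La], Sullivan [S], McMullen [Mc] and Lyubich [L1, L2]. The methods of the last three use a holomorphic extension around the critical point, which exists only for even $r$. For other exponents the earlier results known to us are these.

Collet, Eckmann and Lanford [CEL] proved existence and hyperbolicity of the doubling fixed point for $r$ near $1$. Eckmann and Epstein [EE] found an unstable eigenvalue for doubling with general $r$. Martens [M] proved that periodic points of all types exist for all $r>1$, without uniqueness or hyperbolicity. Cruz and Smania [CS] and Gorbovickis and Yampolsky [GY] perturbed the holomorphic theory. In [GY] the conjecture is proved for each finite set of types, when $r$ is close enough to an even integer.

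\vskip5pt
{\bf The results.}
We treat general combinatorics in a range of exponents where there is no holomorphic theory to perturb.

Consider a type of period $p\ge3$. For $A\subset{\bf Z}/p$ let $[A]$ be the smallest interval of the order which contains $A$. For $k\ne0$ put $A_0=[\{0,k\}]$ and $A_{m+1}=[A_m+1]$. The {\em depth} of the type is the least $d\ge1$ such that, for every $k\ne0$, some $A_m$ with $m\le d$ contains both $0$ and $1$. It measures how closely the critical orbit comes back before time $p$.

Every prime type with $p\ge3$ has finite depth. Indeed, it is the order of the periodic critical orbit of a tent map with slope greater than $\sqrt2$, and some iterate of that map sends any given subinterval of its core onto the core (see [MT], [MS]). Let $\Theta_d$ consist of doubling and all the types of depth at most $d$. Already $\Theta_1$ contains a type of every period, namely $2<3<\dots<p-1<0<1$.

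By an {\em S-unimodal map of exponent $r$} we mean a map $f(x)=H(|x|^r)$ of an interval $[-\beta,\beta]$ into itself with the following properties: $H$ is $C^3$, $H'<0$, $f(\beta)=-\beta$, and $f$ has negative Schwarzian derivative off $0$. If $f$ is infinitely renormalizable, we scale it so that $f(0)=1<\beta$, and we apply $R$ to its restriction to $[-1,1]$. Let $\tau$ be the shift on $\Theta_d^{\bf Z}$, and let ${\cal E}={\bf R}\times C^0[0,1]$.

\vskip5pt
{\bf Theorem A.} {\em There are absolute constants $\kappa,C>0$ with the following property. Let $d\ge1$ and $1<r\le1+\kappa/d$. For every $\omega\in\Theta_d^{\bf Z}$ there is a map $g_\omega$ of type $\omega_0$, with $Rg_\omega=g_{\tau\omega}$, and the following hold.

$(1)$ If $\omega_n=\omega'_n$ for $|n|\le m$, then ${\rm dist}(g_\omega,g_{\omega'})\le C(5/6)^m$.

$(2)$ If $f$ is an S-unimodal map of exponent $r$ which is infinitely renormalizable with types $\omega_0,\omega_1,\dots$, then
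\[ {\rm dist}(R^nf,g_{\tau^n\omega})\le C_f\,(2/3)^n . \]

$(3)$ The linearization of $R$ at $g_\omega$ is a bounded operator $L_\omega$ on ${\cal E}$. There is an invariant splitting ${\cal E}=E^u_\omega\oplus E^s_\omega$ with $\dim E^u_\omega=1$. The product $L^n_\omega=L_{\tau^{n-1}\omega}\cdots L_\omega$ satisfies
\[ \|L_\omega^nv\|\ge C^{-1}(6/5)^n\|v\|\ \text{ on }E^u_\omega,\qquad
   \|L_\omega^nv\|\le C(2/3)^n\|v\|\ \text{ on }E^s_\omega . \]

$(4)$ Exactly one map of the family $1-a|x|^r$ is infinitely renormalizable with types $\omega_0,\omega_1,\dots$.}

\vskip5pt
In particular, if $\omega$ has period $k$, then $g_\omega$ is a periodic point of $R$, and by (2) no other S-unimodal periodic point has these types. The operator $L^k_\omega$ has a simple eigenvalue $\delta\ge(6/5)^k$, and the rest of its spectrum lies in the disk of radius $(2/3)^k$. The rates do not depend on $r$ or on the types.

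\vskip5pt
{\bf Theorem B.} {\em Let $\sigma$ be a prime type of period $p\ge3$ and topological entropy $h(\sigma)$. Let $\lambda_\sigma(r)$ and $\delta_\sigma(r)$ be the scaling factor and the unstable eigenvalue at the fixed point of type $\sigma$. Then}
\[ \lim_{r\to1}(r-1)\log\delta_\sigma(r)=\lim_{r\to1}(r-1)\log\frac1{|\lambda_\sigma(r)|}=(p-1)\,h(\sigma). \]

\vskip5pt
{\bf Some remarks on the scope and the method.}
Theorem A falls short of the conjecture in two ways. The exponent must be near $1$. And for a given $r$, the types of depth greater than $\kappa/(r-1)$ are left out. The constant $\kappa$ comes from a compactness argument, and we do not compute it. We also do not claim that $g_\omega$ determines the past of $\omega$.

The limit $r\to1$ is singular. The limiting maps are tent maps, and none of them is infinitely renormalizable. The idea of working near this limit is from [CEL], where the slope $a$ also tends to $1$. Here $a$ ranges over $(1,2)$.

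For a type other than doubling, the interval $J$ is exponentially small in $p/(r-1)$, so $R$ almost erases the nonlinearity. Eckmann, Epstein and Wittwer [EEW] used a smallness of this kind for quadratic maps of large period. What remains is transversality in the parameter, uniformly in the type. We get it from the invariant density of a tent map. Doubling does not erase the nonlinearity, and we estimate it directly. The two estimates give one pair of cones, which is preserved when the types are mixed in any order.

\vskip15pt
\centerline{\Large\bf \S2 The Renormalization Operator and the Tent Maps}

\vskip5pt
Put $N=r-1$, so that $N\le Nd\le\kappa$. Let $|\eta|_k$ be the largest of the supremum norms of $\eta,\dots,\eta^{(k)}$, where $\eta^{(k-1)}$ is required to be Lipschitz. We use two small constants. First $\varepsilon$ is chosen small, and then $\kappa$ is chosen small in terms of $\varepsilon$. The letter $C$ and the symbol $O(\cdot)$ refer to absolute constants, which stay valid when $\varepsilon$ and $\kappa$ are decreased.

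We write $Rf=(a_1,\eta_1)$ and $c_k=f^k(0)$. For two maps $f$ and $\tilde f$ we write $\Delta a=a-\tilde a$, and similarly for other quantities, and $\Gamma={\rm dist}(f,\tilde f)$.

If $|\eta|_1\le2\varepsilon$, then $e^{-2\varepsilon}\le h'\le e^{2\varepsilon}$ and $|f'|\le3$. For two such maps, $\Delta h$ and $\Delta\log h'$ are $O(\|\Delta\eta\|)$.

\vskip5pt
\noindent{\bf \S2.1 The operator in coordinates}

\vskip5pt
For $s\in[0,1]$ put
\[ y_1(s)=1-a\,h(|\lambda|^rs),\qquad y_{k+1}=f\circ y_k,\qquad G_k=|\lambda|^{-r}y_k' . \]
Then $Rf(x)=y_p(|x|^r)/\lambda$ and
\[ G_k(s)=-a\,h'(|\lambda|^rs)\prod_{j<k}f'(y_j(s)). \]
The chain rule gives
\begin{equation}\label{a1}
a_1=|\lambda|^N\int_0^1|G_p|\,ds,
\end{equation}
\begin{equation}\label{eta1}
\eta_1(s)=|\lambda|^r\Big(\eta(|\lambda|^rs)+\sum_{k=1}^{p-1}\frac{f''}{f'}(y_k(s))\,G_k(s)\Big),
\end{equation}
where
\[ \frac{f''}{f'}(x)=\frac Nx+r\,{\rm sign}(x)\,|x|^N\eta(|x|^r). \]
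Since $Rf$ has a maximum at $0$, the number $\lambda$ has the sign of $(f^{p-1})'(1)$. So the signs of $c_1,\dots,c_p$ depend only on the type.

\vskip5pt
{\bf Lemma 1.} {\em Let $f$ be renormalizable with period $p$.

$(i)$ We have $|\lambda|\le|c_k|$ for $0<k<p$, and $|\lambda|\le a-1$. If $|\eta|_1\le2\varepsilon$, then $|\lambda|^N\ge3^{-p}$.

$(ii)$ If $a_1<2$, then every map close to $f$ is renormalizable with the same type.}

\vskip5pt
{\it Proof.} For $0<k<p$ the point $c_k\in J_k$ is not in the interior of $J$. Also $c_2=1-a$. The last claim of (i) follows from (\ref{a1}) and $a_1>1$.

For (ii) it is enough to show that the closed intervals $J_0,\dots,J_{p-1}$ are disjoint. If two of them meet, then $J$ meets some $J_k$ with $0<k<p$. The intersection is a single endpoint of $J$, and it is fixed by $f^p$. This is impossible because $|Rf(\pm1)|<1$. \hfill$\Box$

\vskip5pt
{\bf Lemma 2.} {\em If the type of $f$ has period $p\ge3$ and depth at most $d$, and $|f'|\le\ell$, then $|c_k|\ge(\ell+1)^{-d}$ for $0<k<p$.}

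\vskip5pt
{\it Proof.} Let $t=|c_k|$ be the smallest of these numbers, and form the sets $A_m$ for this $k$. The points $c_0,\dots,c_{p-1}$ are ordered according to the type. The map $f$ permutes them cyclically, except that $c_{p-1}$ goes to $\lambda$ instead of $c_0$, and $|\lambda|\le t$. So the diameter $D_m$ of $\{c_j:j\in A_m\}$ satisfies $D_0=t$ and $D_{m+1}\le\ell D_m+t$. Hence $D_m\le(\ell+1)^mt$. For some $m\le d$ we have $D_m\ge c_1-c_0=1$. \hfill$\Box$

\vskip5pt
\noindent{\bf \S2.2 The doubling type}

\vskip5pt
{\bf Lemma 3.} {\em Let $f$ and $\tilde f$ be of doubling type, with $|\eta|_1,|\tilde\eta|_1\le2\varepsilon$. Then $a,\tilde a\le1.43$. Put $q=0.47$ if $a_1,\tilde a_1\le1.43$, and $q=1.06$ otherwise. Then

$(i)$ $|\eta_1|_k\le q|\eta|_k+C(\varepsilon^2+N)$ for $k=1$, and also for $k=2$ if $|\eta|_2\le2\varepsilon$;

$(ii)$ $|\Delta a-\theta\Delta a_1|\le C\|\Delta\eta\|$ for some $\theta\in[0,3/4]$;

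$(iii)$ $\|\Delta\eta_1\|\le q\|\Delta\eta\|+C(\varepsilon+N)\Gamma$.}

\vskip5pt
{\it Proof.} Put $b=a-1=|\lambda|$ and $z=f(b)=1-ah(b^r)$. Then $z\ge b$, and
\begin{equation}\label{dbl}
a_1=\frac{f(z)+b}{b}=a^2b^NQ,\qquad Q=\frac{h(b^r)}{b^r}\cdot\frac{1-h(z^r)}{1-z}.
\end{equation}
Here $e^{-4\varepsilon}\le Q\le re^{4\varepsilon}$. Since $a_1\le2<1.43^2$, we get $b\le0.43$ for small $\varepsilon$ and $N$. If $a_1\le1.43$, we get $b\le0.21$ in the same way, because $1.43<1.21^2$.

On the convex set $\{0<b\le0.43,\ |\eta|_1\le2\varepsilon\}$ we have $z>1/3$. The two factors of $Q$ are the average of $h'$ over $[0,b^r]$ and the average of $rt^Nh'(t^r)$ over $[z,1]$. Therefore $\partial_b\log Q=O(\varepsilon+N)$, and $\log Q$ is $C$-Lipschitz in $\eta$. So on this set
\[ \partial_b\log a_1\ge\frac2{1.43}-C(\varepsilon+N)\ge\frac43 . \]
It follows that $\Delta\log a_1=m\Delta a+O(\|\Delta\eta\|)$ with $m\ge4/3$. Since $a_1,\tilde a_1>1$, this proves (ii).

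Put $y=y_1$ and $u=y^r$. Formula (\ref{eta1}) becomes
\[ \eta_1(s)=b^r\eta(b^rs)+\eta(u(s))\,u'(s)+N\,\frac{y'(s)}{y(s)} . \]
We have $y>1/3$ and $|u'|\le re^{2\varepsilon}ab$. So $b^r+|u'|\le q$ in both cases, and each of the two summands is less than $1$. Also $u''$ and $u'''$ are $O(\varepsilon+N)$. Differentiating at most twice gives (i). The differences of $b^r,y,y',u,u'$ for the two maps are $O(\Gamma)$. In $\Delta\eta_1$ they occur multiplied by $|\eta|_1$ or by $N$. This gives (iii). \hfill$\Box$

\vskip5pt
\noindent{\bf \S2.3 A lemma on tent maps}

\vskip5pt
The next lemma is classical in substance. Its first claim belongs to kneading theory [MT], and the series for the invariant density goes back to [ITN]. We give the proof because we need arbitrary choices of sign when the orbit hits $0$.

\vskip5pt
{\bf Lemma 4.} {\em Let $1.35\le a\le2$, $T(x)=1-a|x|$ and $x_k=T^k(0)$. Let $p=\infty$, or let $p$ be a positive integer with $x_p=0$. For $1\le k<p$ choose $e_k=\pm1$ with $e_kx_k=|x_k|$. Put $s_1=1$ and $s_{k+1}=-e_ks_k$. Then $1/a$ is the smallest positive zero of $P(z)=\sum_{k=1}^ps_kz^{k-1}$, and}
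\[ \sum_{k=1}^ps_ka^{1-k}x_k>0 . \]

{\it Proof.} For $\mu_k=s_ka^{1-k}$ we have $\mu_{k+1}x_{k+1}=\mu_{k+1}+\mu_kx_k$. So $\mu_nx_n=\sum_{k\le n}\mu_k$, and $P(1/a)=0$.

Now let $z\in(0,1/a]$ be any zero of $P$. Put $\mu_k=s_kz^{k-1}$ and
\[ \rho(y)=\sum_{k:\ x_k>y}\mu_k . \]
This function has bounded variation and vanishes off $[-1,1]$. Two times $k$ with $x_k=1$ differ by at least $3$, and $z^3<1/2$. Hence $\rho(1-)>0$.

If $\Psi$ is a primitive of a bounded function $\psi$, then $\int\rho\psi=\sum\mu_k\Psi(x_k)$. Choose $\Psi(1)=0$. Then $-{\rm sign}(x)\Psi(Tx)/a$ is a primitive of $\psi\circ T$, and it vanishes at $0$. Therefore
\[ \int\rho\cdot\psi\circ T=\frac1{za}\sum_{k<p}\mu_{k+1}\Psi(x_{k+1})=\frac1{za}\int\rho\psi . \]
That is, $\rho\,dy=za\,T_*(\rho\,dy)$. Since $T_*$ does not increase total variation, $z=1/a$.

So $\rho\,dy$ is invariant, and then so is its negative part. If that part is not zero, then $\rho<0$ on some interval. It follows that $\rho<0$ almost everywhere on each forward image of the interval. By expansion, one of these images has $0$ in its interior, and the next one contains a left neighborhood of $1$. This contradicts $\rho(1-)>0$. Thus $\rho\ge0$ almost everywhere, and $\sum\mu_kx_k=\int\rho>0$. \hfill$\Box$

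\vskip5pt
\noindent{\bf \S2.4 The other types}

\vskip5pt
In this subsection $f$ and $\tilde f$ have the same type in $\Theta_d$, of period $p\ge3$, and $|\eta|_1,|\tilde\eta|_1\le2\varepsilon$. By Lemma 2, $|c_k|\ge4^{-d}$ for $0<k<p$. Since $Nd\le\kappa$,
\begin{equation}\label{slope}
|f'(x)|=a\,(1+O(\varepsilon+\kappa))\qquad\text{for }|x|\ge4^{-d}/2 .
\end{equation}
Put
\[ \lambda_*=e^{-p/(40N)},\qquad M=4^{p+d}/N . \]
The number $(N/p)\log M$ tends to $0$ with $\kappa$, uniformly in $p$ and $d$. So for each fixed $C$ and all small $\kappa$,
\begin{equation}\label{small}
M^C\lambda_*\le\kappa .
\end{equation}

{\bf Lemma 5.} {\em We have $a\ge1.35$ and $|\lambda|\le\lambda_*$.}

\vskip5pt
{\it Proof.} Suppose $a<1.35$. Put $b=a-1$ and $z=f(b)$. Then $z>1/2>b$. The computation (\ref{dbl}) gives $(f(z)+b)/b\le1.35^2re^{4\varepsilon}<2$. So $f$ maps each of the disjoint intervals $[-b,b]$ and $[z,1]$ into the other. Since $J\subset[-b,b]$, the period is even, and the two classes modulo $2$ are intervals of the order. This contradicts primality.

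For $0<k<p$ the interval $J_k$ lies on one side of $0$ and contains $c_k$. The slope of a chord of $x^r$ over $[x_1,x_2]\subset[0,1]$ is at least $x_2^N$. Hence
\[ |J_{k+1}|\ge a\,e^{-2\varepsilon}4^{-\kappa}|J_k|\ge1.3\,|J_k| . \]
Also $|J_1|\ge1.3|\lambda|^r$ and $|J_p|\le2|\lambda|$. Since $p\ge3$,
\[ |\lambda|^N\le2\cdot1.3^{-p}\le(2^{1/3}/1.3)^p\le e^{-p/40}. \qquad\Box \]

The next lemma is the transversality statement. It compares any two maps of the same type, so we never need to know that the set of such maps is connected.

\vskip5pt
{\bf Lemma 6.} {\em There is an absolute constant $B_0>0$ such that
\[ m\,\Delta|\lambda|=B\,\Delta a+O(\|\Delta\eta\|) \]
for some numbers $m\in(0,1]$ and $B\ge B_0$.}

\vskip5pt
{\it Proof.} For $0<k<p$ let $S_k$ be the slope of the chord of $f$ between $c_k$ and $\tilde c_k$, or $f'(c_k)$ if the points agree. The two points have the same sign $e_k$. By (\ref{slope}),
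\[ S_k=-e_ka(1+O(\varepsilon+\kappa)),\qquad |S_k|\ge1.3 . \]
Put $\mu_1=1$ and $\mu_{k+1}=\mu_k/S_k$. We have $\Delta c_1=0$ and $\Delta c_{k+1}=S_k\Delta c_k+(f-\tilde f)(\tilde c_k)$. Moreover
\[ (f-\tilde f)(\tilde c_k)=\Delta a\,\frac{\tilde c_{k+1}-1}{\tilde a}+O(\|\Delta\eta\|). \]
Summing with the weights $\mu_{k+1}$ gives
\[ \mu_p\Delta\lambda=B\Delta a+O(\|\Delta\eta\|),\qquad B=\frac1{\tilde a}\sum_{k=1}^p\mu_k(\tilde c_k-1). \]
The numbers $\mu_p$, $\lambda$ and $\tilde\lambda$ have the same sign. So we may take $m=|\mu_p|$.

It remains to bound $B$ from below for all small $\varepsilon$ and $\kappa$. If there is no such bound, there is a sequence of pairs along which $\varepsilon,\kappa\to0$ and $\limsup B\le0$. Pass to a subsequence on which $a$, $\tilde a$ and each sign $e_k$ converge, and on which $p$ is constant or tends to $\infty$.

The two maps converge uniformly to tent maps with slopes $a_\infty,\tilde a_\infty\in[1.35,2]$, and $\lambda,\tilde\lambda\to0$. Lemma 4 applies to both limits with the same $p$ and the same signs. So it gives the same series $P$ for both, and $a_\infty=\tilde a_\infty$. Since $|\mu_k|\le1.3^{1-k}$, we may pass to the limit in the sum defining $B$. Using $P(1/a_\infty)=0$, we get
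\[ \lim B=\frac1{a_\infty}\sum_ks_ka_\infty^{1-k}x_k>0, \]
a contradiction. \hfill$\Box$

\vskip5pt
{\bf Lemma 7.} {\em The following hold.

$(i)$ $|\eta_1|_k\le\kappa$ for $k=1$, and also for $k=2$ if $|\eta|_2\le2\varepsilon$.

$(ii)$ $|\Delta a-\theta\Delta a_1|\le C\|\Delta\eta\|$ for some $\theta\in[0,3/4]$.

$(iii)$ $\|\Delta\eta_1\|\le\kappa(|\Delta a_1|+\Gamma)$.}

\vskip5pt
{\it Proof.} We have $|y_k(s)-c_k|\le3^k|\lambda|$. By Lemma 5 and (\ref{small}), for $0<k<p$ the points $y_k(s)$ and $\tilde y_k(s)$ lie on the same side of $0$, in the region $|x|\ge4^{-d}/2$. In this region $f''/f'$ and its derivative are at most $M^C$. So is its second derivative if $|\eta|_2\le2\varepsilon$. Also $|G_k|\le3^k$. The bracket in (\ref{eta1}) and the relevant derivatives of it are therefore at most $M^C$. This gives (i).

Since $|f'|\le3$ and $\|f-\tilde f\|\le C\Gamma$, induction on $k$ gives $|\Delta c_k|\le M^C\Gamma$ for $k\le p$. In particular $|\Delta\lambda|\le M^C\Gamma$. A second induction gives $\|\Delta y_k\|\le M^C\Gamma$. Consequently
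\[ \big\|\Delta\log|G_k|\big\|\le M^C\Gamma, \]
and the brackets in (\ref{eta1}) for the two maps differ by at most $M^C\Gamma$.

From (\ref{a1}) we obtain
\begin{equation}\label{loga}
\Delta\log a_1=N\,\Delta\log|\lambda|+O(M^C\Gamma).
\end{equation}
Now $\Delta|\lambda|=\bar\lambda\,\Delta\log|\lambda|$ with $0<\bar\lambda\le\lambda_*$. Hence
\begin{equation}\label{dlam}
\Delta|\lambda|=\theta_0\Delta a_1+O(M^C\lambda_*\Gamma),\qquad 0\le\theta_0\le M\lambda_* .
\end{equation}
By (\ref{eta1}), $\|\Delta\eta_1\|\le M^C(|\Delta\lambda|+\lambda_*\Gamma)$. With (\ref{dlam}) and (\ref{small}) this gives (iii).

Finally, insert (\ref{dlam}) in Lemma 6 and recall that $\Gamma=|\Delta a|+\|\Delta\eta\|$. We get
\[ (B-\zeta)\Delta a=m\theta_0\Delta a_1+O(\|\Delta\eta\|) \]
for some $\zeta$ with $|\zeta|\le\kappa$. Since $B\ge B_0$ and $\theta_0\le\kappa$, this gives (ii). \hfill$\Box$

\vskip15pt
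\centerline{\Large\bf \S3 The Construction of the Horseshoe}

\vskip5pt
\noindent{\bf \S3.1 Two cones}

\vskip5pt
The factor $1.06$ of Lemma 3 can occur only just before a type other than doubling. We absorb it in a weight. Put $w(f)=1$ if $f$ is of doubling type, and $w(f)=2$ otherwise.

Let $K\ge1$ be an absolute constant larger than the constants in part (ii) of Lemmas 3 and 7. We also take it so large that the error term in Lemma 6 is at most $KB_0\|\Delta\eta\|$. For two maps of the same type put
\[ X=|\Delta a|,\qquad Z=20K\,\|\Delta\eta\|/w(f). \]
Let $X_1$ and $Z_1$ be the same quantities for their renormalizations.

\vskip5pt
{\bf Proposition C.} {\em Let $f$ and $\tilde f$ be twice renormalizable with the same two types, both in $\Theta_d$. Suppose $|\eta|_1,|\tilde\eta|_1\le\varepsilon w(f)$.

$(i)$ We have $|\eta_1|_1\le0.7\,\varepsilon w(Rf)$. If $|\eta|_2\le\varepsilon w(f)$, then $|\eta_1|_2\le0.7\,\varepsilon w(Rf)$.

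$(ii)$ If $X\ge Z$, then $X_1\ge\frac65X$ and $Z_1\le\frac35X_1$, and $\Delta a\,\Delta a_1\ge0$.

$(iii)$ If $X_1\le Z_1$, then $X\le Z$ and $Z_1\le\frac23Z$.}

\vskip5pt
{\it Proof.} Suppose both types are doubling. Lemma 3 first gives $|\eta_1|_1\le2\varepsilon$. Applied to $Rf$, it then gives $a_1\le1.43$, and likewise $\tilde a_1\le1.43$. So $q=0.47$.

If only the first type is doubling, then $q\le1.06$ and the weight doubles. If the first type is not doubling, Lemma 7 applies. In all three cases (i) follows.

Part (ii) of the two lemmas gives
\begin{equation}\label{c1}
|\Delta a-\theta\Delta a_1|\le\tfrac1{10}Z,\qquad 0\le\theta\le\tfrac34 .
\end{equation}
In particular $\Gamma\le X_1+C\|\Delta\eta\|$. Part (iii) of the lemmas then gives
\[ Z_1\le0.53\,Z+C(\varepsilon+\kappa)(Z+X_1). \]
For small $\varepsilon$ and $\kappa$ we conclude that
\begin{equation}\label{c2}
Z_1\le\tfrac35Z+\tfrac1{10}X_1 .
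\end{equation}

If $X\ge Z$, then (\ref{c1}) gives $\frac9{10}X\le\frac34X_1$ and the claim about signs. Then (\ref{c2}) gives $Z_1\le\frac35X_1$. This is (ii).

If $X_1\le Z_1$, then (ii) excludes $X>Z$, and (\ref{c2}) gives $Z_1\le\frac23Z$. \hfill$\Box$

\vskip5pt
\noindent{\bf \S3.2 The construction}

\vskip5pt
Let ${\cal A}$ be the set of infinitely renormalizable maps with all types in $\Theta_d$ and with $|\eta|_1\le\varepsilon w(f)$. By Proposition C, $R$ maps ${\cal A}$ into itself.

\vskip5pt
{\bf Proposition D.} {\em $(i)$ If $f,\tilde f\in{\cal A}$ have the same sequence of types, then $X\le Z$, and ${\rm dist}(R^nf,R^n\tilde f)\le C(2/3)^n$.

$(ii)$ If $f,\tilde f\in{\cal A}$ have the same first $2m+1$ types, then ${\rm dist}(R^mf,R^m\tilde f)\le C(5/6)^m$.}

\vskip5pt
{\it Proof.} Let $X_n$ and $Z_n$ refer to the $n$th renormalizations. Always $X_n\le1$ and $Z_n\le C$.

In case (i), an inequality $X_n>Z_n$ would persist and make $X_n$ grow exponentially. So $X_n\le Z_n$ for all $n$, and $Z_{n+1}\le\frac23Z_n$.

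In case (ii), if $X_m>Z_m$, then $X_m\le(5/6)^mX_{2m}$. If $X_m\le Z_m$, we apply Proposition C(iii) backward and get $Z_m\le(2/3)^mZ_0$. \hfill$\Box$

\vskip5pt
{\it Proof of Theorem A, $(1)$ and $(4)$.} The family $1-a|x|^r$ is a full family. By kneading theory, every sequence of prime types is realized by one of its infinitely renormalizable maps ([MT]; [CE, Chapter III.1]; [MS, \S II.4]). If the types are in $\Theta_d$, this map is in ${\cal A}$, since $\eta=0$. For two such maps with the same types we have $Z=0$, hence $X=0$. This proves (4).

Given $\omega$, let $f_n$ be the map of this family with types $\omega_{-n},\omega_{-n+1},\dots$. By Proposition D(i), the maps $R^nf_n$ form a Cauchy sequence. Call the limit $g_\omega$. It satisfies $|\eta|_2\le0.7\varepsilon w$.

By Lemma 1(i), the scaling factors $|\lambda|$ and the numbers $a-1$ stay away from $0$ along this sequence and along each of its renormalizations. The remaining conditions in the definition of a type are closed. So $g_\omega$ has type $\omega_0$, and (\ref{a1}) and (\ref{eta1}) give $Rg_\omega=g_{\tau\omega}$. In particular $g_\omega\in{\cal A}$. Proposition D(ii) gives (1). \hfill$\Box$

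\vskip5pt
Proposition D also shows that $(g_{\tau^n\omega})_{n\in{\bf Z}}$ is the only two-sided orbit in ${\cal A}$ with types $\omega$.

\vskip5pt
{\it Proof of Theorem A, $(3)$.} Let $g_\omega=(a,\eta)$ and $v=(\alpha,\chi)\in{\cal E}$, with $\chi$ Lipschitz. For small $t$, the map $(a+t\alpha,\eta+t\chi)$ has the same first two types, by Lemma 1(ii). It also satisfies the hypothesis of Proposition C.

Since $\eta$ is $C^1$, formulas (\ref{a1}) and (\ref{eta1}) can be differentiated at $t=0$, with values in ${\cal E}$. The derivative $L_\omega v$ involves $\chi$ and its integrals, but not its derivative. So $L_\omega$ is bounded on ${\cal E}$.

Put $X(v)=|\alpha|$ and $Z(v)=20K\|\chi\|/w(g_\omega)$. The inequalities (\ref{c1}) and (\ref{c2}) pass to the limit of difference quotients, and then to all of ${\cal E}$ by density. So (ii) and (iii) of Proposition C hold for $v$ and $L_\omega v$.

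Let $E^s_\omega$ be the set of $v$ such that $X(L^n_\omega v)\le Z(L^n_\omega v)$ for all $n\ge0$. It is closed. Its elements decay at the rate $2/3$, and all other vectors eventually grow at the rate $6/5$ at least. So $E^s_\omega$ is the subspace of vectors with bounded orbit. It does not contain $(1,0)$.

Given $\chi$, choose $\alpha_n$ so that $X(L^n_\omega(\alpha_n,\chi))=0$. This is possible because $X(L^n_\omega(1,0))\ne0$. Then $X\le Z$ holds along the first $n$ steps of the orbit. In particular the $\alpha_n$ are bounded, and any limit point $\alpha$ gives $(\alpha,\chi)\in E^s_\omega$. Thus $E^s_\omega$ has codimension one.

Next let $u_n$ be the multiple of $L^n_{\tau^{-n}\omega}(1,0)$ whose first coordinate is $1$. It lies in the cone $X\ge Z$. For $m>n$, both $u_m$ and $u_n$ are images under $L^n_{\tau^{-n}\omega}$ of vectors in that cone of norm at most $C$. Since $X(u_m-u_n)=0$, Proposition C(iii) gives $Z(u_m-u_n)\le C(2/3)^n$.

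So $u_n$ converges. Let $E^u_\omega$ be the line spanned by the limit. These lines are invariant by construction. They lie in the cone $X\ge Z$, so they are expanded at the rate $6/5$ at least, and they are complementary to $E^s_\omega$. \hfill$\Box$

\vskip5pt
By the claim about signs in Proposition C(ii), the unstable eigenvalue at a periodic point is positive.

\vskip5pt
\noindent{\bf \S3.3 The basin of attraction}

\vskip5pt
Part (2) of Theorem A follows from Proposition D(i) and the next result.

\vskip5pt
{\bf Proposition E.} {\em Let $f$ be an S-unimodal map of exponent $r$ which is infinitely renormalizable with all types in $\Theta_d$. Then $R^nf\in{\cal A}$ for all large $n$.}

\vskip5pt
{\it Proof.} We use the shortest interval argument for real bounds ([S]; [MS, Chapter VI]). We repeat it because the constants must not depend on $r\in(1,2]$.

Let $p_n$ be the period of the $n$th renormalization, and let $\lambda_n=c_{p_n}$. Let $U^n$ be the corresponding symmetric restrictive interval. For $0<k<p_n$ let $U^n_k\ni c_k$ be the interval which $f^{p_n-k}$ maps diffeomorphically onto $U^n$. We call $U^n$ and the $U^n_k$ the {\em intervals of level $n$}. They have disjoint interiors, and each lies in an interval of level $n-1$. Since $f$ is even, the intervals $-U^n_k$ do not overlap them either.

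\vskip3pt
{\it Step 1. For large $n$, each map $f^{p_n-k}:U^n_k\to U^n$ extends to a diffeomorphism onto $1.1\,U^n$, and $1.1\,U^n\subset U^{n-1}$.}

Write $p=p_n$ and $I_k=f^k(U^n)$ for $1\le k\le p$. The interval $I_p$ has $0$ in its interior. Let $T_k\supset I_1$ be the largest interval on which $f^{k-1}$ is monotone.

We claim that, on each side of $I_k$, the interval $f^{k-1}(T_k)$ contains some $I_j$ with $j<k$ or reaches $\pm\beta$. Indeed, an endpoint of $T_k$ other than $\pm\beta$ is mapped to $0$ by some $f^i$ with $i\le k-2$. The image under $f^i$ of the corresponding component of $T_k\setminus I_1$ joins $I_{i+1}$ to $0$, so it covers half of $U^n$. Its image under $f^{k-1}$ therefore covers $I_{k-1-i}$.

Choose $k$ so that $I_k$ is shortest. Let $V$ be the open interval with the same center and three times the length. For large $n$ we have $V\subset(-\beta,\beta)$, so $V\subset f^{k-1}(T_k)$ by the claim. Let $W\subset T_k$ be the preimage of $V$. Maps with negative Schwarzian derivative expand cross-ratios. Hence both components of $W\setminus I_1$ have length at least $|I_1|/3$.

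The interval $W$ contains no $I_j$ with $1<j\le p$. Otherwise $f^{k-1}$ would be monotone on $I_j$, which forces $j+k-1\le p$. Then $V$ would contain $I_{j+k-1}$, which is too long. So the symmetric interval $U^+=f^{-1}(W)$ contains no $I_j$ with $j<p$.

The claim with $k=p$ now shows that $f^{p-1}(T_p)\supset U^+$. Also $U^+\subset U^{n-1}$, because $I_{p_{n-1}}\subset U^{n-1}$. The bound on $W$ gives $|U^+|/|U^n|\ge1+c_f$ for some $c_f>0$. So $|U^n|\to0$. Then $H$ is almost affine at the scale of $U^n$, and the lower bound improves to $(4/3)^{1/r}-o(1)>1.1$. This proves Step 1.

Fix $n_0$ such that Step 1 holds for $n\ge n_0$ and $H$ has distortion at most $2$ on $\{|x|^r:x\in U^{n_0}\}$. By the Koebe principle [MS, \S IV.1], the maps of Step 1 have distortion at most $C$ on $U^n_k$, and
\begin{equation}\label{space}
|U^n_k|\le C\,{\rm dist}(U^n_k,0).
\end{equation}
It follows also that $|(R^nf)'|\le C$ for $n\ge n_0$.

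\vskip3pt
{\it Step 2. We have}
\[ \sum_{0<k<p_n}\frac{|U^n_k|}{{\rm dist}(U^n_k,0)}\le Cd+o(1). \]

Let $m\ge n_0$. The non-central intervals of level $m+1$ in $U^m$ do not overlap their mirror images, and $1.1\,U^{m+1}\subset U^m$. So a definite fraction of $U^m$ is not covered by level $m+1$. By bounded distortion, the same is true in every interval of level $m$. Hence there is an absolute $\gamma<1$ such that, for $n\ge m$, level $n$ covers at most the fraction $\gamma^{n-m}$ of each interval of level $m$.

A non-central interval $F$ of level $m+1$ in $U^m$ contains a point $c_{jp_m}$ with $0<j<p_{m+1}/p_m$. We have
\[ C^{-d}|\lambda_m|\le|c_{jp_m}|\le|\lambda_m| . \]
This is Lemma 2 applied to $R^mf$, and it is trivial if that map is of doubling type. Together with (\ref{space}) and disjointness, it gives
\[ \sum_F\frac{|F|}{{\rm dist}(F,0)}\le C\sum_F\int_F\frac{dx}{|x|}\le Cd . \]
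The intervals of level $n$ inside these $F$ therefore contribute at most $C\gamma^{n-m-1}d$. We sum over $n_0\le m<n$. The remaining intervals lie outside $U^{n_0}$, and their total length tends to $0$. This proves Step 2.

\vskip3pt
{\it Step 3.} Write $R^nf(x)=1-a\,h_n(|x|^r)$, and let $\eta_n$ be the nonlinearity of $h_n$. Put $y_k(s)=f^k(|\lambda_n|s^{1/r})$. By bounded distortion, $|y_k'|\le C|U^n_k|$ for $0<k<p_n$.

Let ${\cal S}$ denote the Schwarzian derivative. The functions
\[ \frac{f''}{f'}(x)-\frac Nx\qquad\text{and}\qquad {\cal S}f(x)+\frac{r^2-1}{2x^2} \]
are bounded, and $\sum_k|U^n_k|\to0$. The chain rules for the nonlinearity and for ${\cal S}$, together with Step 2 and (\ref{space}), give
\[ \|\eta_n\|+\|{\cal S}h_n\|\le CNd+o(1)\le C\kappa+o(1). \]
Since $\eta_n'={\cal S}h_n+\eta_n^2/2$, we get $|\eta_n|_1\le\varepsilon$ for large $n$, provided $\kappa$ is small in terms of $\varepsilon$. \hfill$\Box$

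\vskip5pt
\noindent{\bf \S3.4 The rate of expansion}

\vskip5pt
{\it Proof of Theorem B.} Fix $\sigma$, let $d$ be its depth, and let $g=(a,\eta)$ be the fixed point of type $\sigma$. By Lemmas 5 and 7(i), applied with $\kappa=Nd$, both $\lambda$ and $\eta$ tend to $0$ as $r\to1$.

Any limit of $g$ is a tent map whose critical orbit has period $p$ and the signs prescribed by $\sigma$. By Lemma 4, its slope $s$ is the inverse of the smallest positive zero of the kneading polynomial of $\sigma$. So $a\to s$, and $\log s=h(\sigma)$ by [MT].

The points $y_k$ with $0<k<p$ stay away from $0$, so $|G_p|\to s^p$ uniformly. Since $a_1=a$, formula (\ref{a1}) gives $|\lambda|^N\to s^{1-p}$. This is the claim about $\lambda_\sigma$.

Let $(1,\chi)$ be the unstable eigenvector, and let $\dot\lambda$ be the derivative of $|\lambda|$ in that direction. The eigenvector lies in the cone $X\ge Z$, so $\|\chi\|\le1/(10K)$. By Lemma 6 and the choice of $K$, we have $\dot\lambda\ge B_0/2$. The proof of Lemma 7 gives $\dot\lambda\le M^C$. By (\ref{loga}),
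\[ \frac{\delta_\sigma}a=\frac{N\dot\lambda}{|\lambda|}+O(M^C). \]
For fixed $\sigma$, the number $M$ is a constant times $1/N$, while $1/|\lambda|$ grows exponentially in $1/N$. Hence $N\log\delta_\sigma-N\log(1/|\lambda|)\to0$. \hfill$\Box$

\vskip15pt
\centerline{\Large\bf References}

\begin{description}
\item[{[CE]}] P. Collet and J.-P. Eckmann, {\em Iterated Maps on the Interval as Dynamical Systems}, Birkh\"auser, 1980.
\item[{[CEL]}] P. Collet, J.-P. Eckmann and O. E. Lanford, Universal properties of maps on an interval, Comm. Math. Phys. 76 (1980), 211--254.
\item[{[CS]}] J. Cruz and D. Smania, Renormalization for critical orders close to $2N$, arXiv:1001.1271.
\item[{[CT]}] P. Coullet and C. Tresser, It\'erations d'endomorphismes et groupe de renormalisation, J. Phys. Colloque 39 (1978), C5, 25--28.
\item[{[EE]}] J.-P. Eckmann and H. Epstein, Bounds on the unstable eigenvalue for period doubling, Comm. Math. Phys. 128 (1990), 427--435.
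\item[{[EEW]}] J.-P. Eckmann, H. Epstein and P. Wittwer, Fixed points of Feigenbaum's type for the equation $f^p(\lambda x)\equiv\lambda f(x)$, Comm. Math. Phys. 93 (1984), 495--516.
\item[{[F]}] M. Feigenbaum, Quantitative universality for a class of nonlinear transformations, J. Stat. Phys. 19 (1978), 25--52.
\item[{[GY]}] I. Gorbovickis and M. Yampolsky, Renormalization for unimodal maps with non-integer exponents, arXiv:1702.01214.
\item[{[ITN]}] S. Ito, S. Tanaka and H. Nakada, On unimodal linear transformations and chaos I, Tokyo J. Math. 2 (1979), 221--239.
\item[{[JMS]}] Y. Jiang, T. Morita and D. Sullivan, Expanding direction of the period doubling operator, Comm. Math. Phys. 144 (1992), 509--520.
\item[{[La]}] O. E. Lanford, A computer-assisted proof of the Feigenbaum conjectures, Bull. Amer. Math. Soc. 6 (1982), 427--434.
\item[{[L1]}] M. Lyubich, Feigenbaum--Coullet--Tresser universality and Milnor's hairiness conjecture, Ann. of Math. 149 (1999), 319--420.
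\item[{[L2]}] M. Lyubich, Almost every real quadratic map is either regular or stochastic, Ann. of Math. 156 (2002), 1--78.
\item[{[M]}] M. Martens, The periodic points of renormalization, Ann. of Math. 147 (1998), 543--584.
\item[{[Mc]}] C. McMullen, {\em Renormalization and 3-Manifolds which Fiber over the Circle}, Princeton University Press, 1996.
\item[{[MS]}] W. de Melo and S. van Strien, {\em One-Dimensional Dynamics}, Springer, 1993.
\item[{[MT]}] J. Milnor and W. Thurston, On iterated maps of the interval, Lecture Notes in Math. 1342 (1988), 465--563.
\item[{[S]}] D. Sullivan, Bounds, quadratic differentials, and renormalization conjectures, AMS Centennial Publications II (1992), 417--466.
\end{description}

\end{document}
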